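\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}
\newtheorem{thr}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PS}{\mathrm{PSPACE}}
\newcommand{\ES}{\mathrm{EXPSPACE}}
\newcommand{\PSp}{\mathrm{PSPACE}/\mathrm{poly}}

\begin{document}
\title{The Computational Power of the Set of Random Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\vspace{1pc}

This paper determines which decidable sets can be recognized in polynomial time by a machine that is told which strings are incompressible, whatever optimal algorithm is used to define complexity. For prefix complexity these are exactly the sets in $\PS$ if the machine must ask all its questions at once, and exactly the sets in $\ES$ otherwise. For plain complexity they are the decidable sets in $\PSp$ in the first case, and all decidable sets in the second.

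\subsection*{Some definitions and notation}
\addcontentsline{toc}{subsection}{Some definitions and notation}

Strings are binary, $l(x)$ is the length of $x$, and $\Lambda$ is the empty string. We write $x\sqsubseteq y$ if $x$ is a prefix of $y$, possibly equal to it. To \emph{pad} a string is to append $10\ldots0$ to it. Logarithms are binary. The \emph{density} of a subset of a finite set is the fraction of the elements that it contains. The density of a set of strings \emph{at length} $\ell$ is its density in $\{0,1\}^\ell$.

The complexity of $y$ with respect to an algorithm $U$ is the least length of a $p$ with $U(p)=y$. An \emph{optimal} algorithm minimizes this function up to an additive constant, and gives the \emph{plain} complexity $C_U$. An algorithm optimal among those with prefix-free domain gives the \emph{prefix} complexity $K_U$. In Levin's dissertation \cite{Lev} these two functions, denoted there by $K$ and $p$, arise as the least majorants for two volume restrictions:
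\[
|\{y:f(y)<a\}|\le 2^a\ \text{ for all }a,\qquad\text{and}\qquad\sum_y2^{-f(y)}\le1 .
\]
We use their standard properties \cite{SUV}. In particular, they differ by $O(\log l(y))$, and $K_U\le f+O(1)$ for every $f$ that is enumerable from above and has $\sum_y2^{-f(y)}<\infty$.

Given an optimal $U$ of either kind, call $y$ \emph{random} if its complexity is at least $l(y)$, and \emph{compressible} otherwise. The set of random strings is denoted by $R$, and its table on all strings of length at most $\ell$ by $R_{\le\ell}$. The complement $N$ of $R$ is enumerable, and $N_t$ is the part enumerated by time $t$. The density of $N$ at length $\ell$ is $\delta_\ell$. Constants may depend on $U$.

The class of sets recognized in polynomial time with oracle $R$ is $\PP^R$. Such a reduction is \emph{nonadaptive} if all queries are written down before any is answered. The classes $\PS$ and $\ES$ consist of the sets recognized in space $n^{O(1)}$ and $2^{n^{O(1)}}$ on inputs of length $n$. In $\PSp$ the machine also receives an advice string of polynomial length that depends only on $n$.

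\section{Introduction}

\subsection{The problem and the main theorem}

Section 2.4 of \cite{Lev} studies what a machine gains from a device that produces random strings. We study what it gains from a device that recognizes them. Without a time limit, such a device is equivalent to an oracle for the halting problem. With a time limit its power may depend on the choice of $U$, while the theory is concerned with properties that do not. Allender, Buhrman and Kouck\'y \cite{ABK} therefore asked what can be done for all $U$.

\begin{dfn}
A set $L$ is \emph{invariantly reducible} to the plain (prefix) random strings if $L\in\PP^R$ for every optimal algorithm of that kind. The reduction, including the exponent of its running time, may depend on the algorithm. \emph{Invariant nonadaptive} reducibility is defined in the same way.
\end{dfn}

\begin{thr}\label{main}
Let $L$ be a decidable set.
\begin{itemize}
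\item[(a)] $L$ is invariantly nonadaptively reducible to the prefix random strings if and only if $L\in\PS$.
\item[(b)] $L$ is invariantly reducible to the prefix random strings if and only if $L\in\ES$.
\item[(c)] $L$ is invariantly nonadaptively reducible to the plain random strings if and only if $L\in\PSp$.
\item[(d)] $L$ is always invariantly reducible to the plain random strings.
\end{itemize}
\end{thr}

Thus the two volume restrictions give oracles of entirely different strength, although their least majorants differ only by a logarithm. We also show that $\PP^R=\NP^R=\PS^R$ for every optimal algorithm of either kind.

\subsection{Earlier results}

The ``only if'' parts of (a) and (b) are known, and we quote them.

\begin{prp}[Allender, Friedman, Gasarch \cite{AFG}]\label{afg}
Let $L$ be decidable. If $L$ is nonadaptively reducible to $R$ in polynomial time for every optimal prefix algorithm, then $L\in\PS$. If $L\in\NP^R$ for every such algorithm, then $L\in\ES$.
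\end{prp}

Cai, Downey, Epstein, Lempp and Miller \cite{CDELM} proved that a set truth-table reducible to $R$ for every optimal prefix algorithm is decidable. So (a) and (b) hold for arbitrary $L$.

The first lower bounds were $\PS\subseteq\PP^R$ \cite{ABKMR}, $\mathrm{NEXP}\subseteq\NP^R$ \cite{ABK}, and the nonadaptive reducibility of all sets in BPP, that is, in probabilistic polynomial time \cite{BFKL}. It was conjectured that the last two are exact \cite{All}, and that the nonadaptive class at least has circuits of polynomial size \cite{ADFHT}. Hirahara gave strong evidence against exactness. He reduced the exponential hierarchy to $R$ nonadaptively in exponential time \cite{Hir1}, and proved $\mathrm{EXP}^{\NP}\subseteq\PP^R$ \cite{Hir2}. Theorem~\ref{main} shows that it is the upper bounds that are exact.

For plain complexity, \cite{AFG} left open whether every decidable set is invariantly nonadaptively reducible. Hirahara and Kawamura \cite{HK} obtained the upper bound $\PS$ when short queries are forbidden. Milovanov \cite{Mil} recently constructed an optimal algorithm for which the halting problem is not in $\PP^R$. Part (c) answers the question of \cite{AFG} negatively, since diagonalization gives decidable sets outside $\PSp$. It also shows that the class in question contains all decidable sets of unary strings, and so is not BPP.

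The rest of this section describes how information can be written into $R$. Sections 2, 3 and 4 prove, respectively, part (a), part (b), and parts (c) and (d).

\subsection{Making strings compressible}

Each of our reductions relies on an auxiliary algorithm, called the \emph{helper}. It has unlimited time, watches the enumeration of $N$, and \emph{requests} that certain strings be compressible. The reduction never runs the helper. The existence of a helper that makes few requests is enough to put the requested strings in $N$.

\begin{thr}\label{req}
(a) There is $\gamma>0$ such that $\delta_\ell\le1-2\gamma$ for all $\ell$. In the prefix case, moreover, $\sum_\ell\delta_\ell\le1/2$.

(b) Let the sets $Z_r$, $r\ge1$, be enumerable uniformly in $r$. Suppose that the supremum (plain case) or the sum (prefix case) of the densities of $Z_r$ at all lengths is $O(2^{-r})$. Then $Z_r\subseteq N$ for all large $r$.
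\end{thr}

\begin{proof}
(a) In the prefix case $\sum_\ell2\delta_\ell\le\sum_{y\in N}2^{-K_U(y)}\le1$. In the plain case take $g\ge1$ with $C_U(y)<l(y)+g$ for all $y$. There are fewer than $2^\ell$ programs shorter than $\ell$, and if $\ell\ge g$, at least $2^{\ell-g}$ of them output strings of length $\ell-g$. Hence $\delta_\ell\le1-2^{-g}$ for all $\ell$.

(b) In the plain case, describe $y\in Z_r$ by a self-delimiting code of $r$ followed by the number of $y$ among the strings of its length in $Z_r$. Write this number with exactly $l(y)-r+g'$ bits, for a suitable constant $g'$, so that it also determines $l(y)$. In the prefix case, use the convergence of $\sum_r\sum_{y\in Z_r}2^{r-l(y)}/r^2$. In both cases the complexity of $y$ is at most $l(y)-r+2\log r+O(1)$.
\end{proof}

From now on $\gamma$ is a fixed power of $1/2$ satisfying (a).

\begin{rem}\label{coarse}
We also use a cruder bound, valid for both complexities. Let a set of at most $2^i$ strings, $i\le2k$, be enumerated by a fixed algorithm from a fixed number of integer parameters not exceeding $k$. Then its elements have complexity at most $i+O(\log k)$.
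\end{rem}

\subsection{Boards and messages}

The helper controls only a small part of $N$, and the rest may be arranged against it. Its messages must therefore be written in a code that survives the addition of many strings. We use a concatenation of the Reed--Solomon and Hadamard codes. It is essential that the number of messages read is proportional to the density, with a constant factor.

\begin{thr}\label{code}
Let $s\ge1$, let $Q$ be a power of two, and let $2^b\ge256s^2Q^3/\gamma^6$. There are sets $G_\tau\subseteq\{0,1\}^b$, $\tau\in\{0,1\}^s$, of density $1/Q$ with the following property. For any $X\subseteq\{0,1\}^b$ of density $\alpha\le1-\gamma$, at most $2\alpha Q/\gamma$ strings $\tau$ have $G_\tau\subseteq X$. One can compute $G_\tau$ from $\tau$, and the list of these $\tau$ from $X$, in time $2^{O(b)}$.
\end{thr}

\begin{proof}
Suppose that $M$ sets of density $1/Q$ lie in a set of density $\alpha$, and that their pairwise intersections have density at most $(1+\eta)/Q^2$. The Cauchy--Schwarz inequality for the sum of their indicators gives $(M/Q)^2\le\alpha\,(M/Q+(1+\eta)M^2/Q^2)$. Hence
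\begin{equation}\label{john}
M\le\alpha Q+\alpha(1+\eta)M .
\end{equation}

Take a field $F$ of characteristic two with $8sQ/\gamma^3<|F|\le16sQ/\gamma^3$, and an additive surjection $\psi:F\to\{0,1\}^{\log Q}$. Let $P_\tau$ be the polynomial of degree less than $s$ whose coefficients are the bits of $\tau$. Read the beginning of a $b$-bit string as a triple $(a,a',u)\in F\times F\times\{0,1\}^{\log Q}$, and define $G_\tau$ by the equation $u=\psi(a'P_\tau(a))$. Two such sets intersect in density at most $(1/Q+s/|F|)/Q\le(1+\gamma/2)/Q^2$. Since $\alpha(1+\gamma/2)\le1-\gamma/2$, inequality \eqref{john} gives the stated bound.

To find the list, call $a\in F$ \emph{good} if the slice of $X$ with first coordinate $a$ has density at most $1-\gamma/2$. At least $\gamma|F|/2$ values are good. For each good $a$, collect the points $(a,y)\in F^2$ such that the slice contains all solutions of $u=\psi(a'y)$. By \eqref{john} with $\eta=0$, there are at most $2Q/\gamma$ such $y$. We obtain $m\le2Q|F|/\gamma$ points. If $G_\tau\subseteq X$, the graph of $P_\tau$ passes through at least $\gamma|F|/2>\sqrt{sm}$ of them.

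The algorithm of Guruswami and Sudan \cite{GS} lists all polynomials of degree at most $s$ that pass through more than $\sqrt{sm}$ of $m$ given distinct points, in deterministic time polynomial in $m$ and $|F|$. We run it and check each candidate.
\end{proof}

\begin{dfn}
For given $s,Q,b$, the \emph{board} $z$ is the set $z\{0,1\}^b$. It is \emph{full} if $N$ has density greater than $1-\gamma$ in it. It \emph{carries the message} $\tau$ if $zG_\tau\subseteq N$. The same terms are used ``at time $t$,'' with $N_t$ in place of $N$.
\end{dfn}

\begin{rem}\label{free}
By Theorem~\ref{req}(a), for every $k$ at least a fraction $\gamma$ of the boards $z\in\{0,1\}^k$ are not full. In particular, the board $\Lambda$ is not full.
\end{rem}

To find such boards we use explicit dispersers.

\begin{prp}[Ta-Shma, Umans, Zuckerman \cite{TUZ}]\label{disp}
There are an integer $c$, depending only on $\gamma$, and an algorithm with the following properties. Given $k\ge0$ and $x\in\{0,1\}^m$, $m\ge2$, it outputs in time $(m+k)^{O(1)}$ a nonempty list $\Gamma_k(x)$ of at most $m^c$ strings of length $k$. For every $Y\subseteq\{0,1\}^k$ of density at least $\gamma$, at most $m^c2^k$ strings $x\in\{0,1\}^m$ have $\Gamma_k(x)\cap Y=\emptyset$.\footnote{For any $H\le2^m$ and constant $\varepsilon$, the paper \cite{TUZ} gives an explicit bipartite graph with left side $\{0,1\}^m$, left degree $D=m^{O(1)}$ and $\Omega(HD/m^3)$ right vertices, in which any $H$ left vertices are adjacent to all but a fraction $\varepsilon$ of the right side. Take $\varepsilon=\gamma/4$, take $H$ a large enough multiple of $m^32^k$, and map the right side onto $\{0,1\}^k$ as evenly as possible. If this $H$ exceeds $2^m$, any lists will do.}
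\end{prp}

\section{Games and Nonadaptive Reductions}

A computation in polynomial space is equivalent to a game of polynomial depth. We let the helper write the winner's moves on a board.\footnote{Reading the moves of competing players from $R$ by list decoding is the idea behind \cite{Hir1}, where the number of rounds is constant.} The difficulty is that messages are unsigned. The board may carry false moves of either player, and many more of them than the helper can write. If the helper answered every move, its work would grow by a constant factor in each round. This section gives a rule for reading the board under which a fixed small fraction of the messages suffices to decide a game of any depth.

\subsection{Games with stakes}

A \emph{game of depth} $n$ is a function $w:\{0,1\}^n\to\{0,1\}$. Players $1$ and $0$ take turns appending a bit to a string, initially empty, and $w$ names the winner. We identify a move with the position $v$ that it produces. The alternative move, obtained by changing the last bit of $v$, is denoted by $v'$.

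\begin{dfn}
A \emph{table of stakes} $\mu$ assigns a nonnegative integer to every move. Put $\mu^+(v)=\sum_{u\sqsupseteq v}\mu(u)$ and $\|\mu\|=\sum_u\mu(u)$. Fix a positive integer $q$. The move $v$ is \emph{admitted} if
\[
q\,\mu(v)>\mu^+(v').
\]
In the \emph{pruned game} only admitted moves are allowed, and a player who has to move and has no admitted move loses. The winner of the pruned game is the \emph{verdict} of $\mu$.
\end{dfn}

So a move must be backed in proportion to everything staked on its alternative and on the continuations of that alternative. Admitted moves have positive stakes. The verdict can therefore be found in time polynomial in $n$ and $\|\mu\|$, with at most $\|\mu\|$ evaluations of $w$.

Fix a winning strategy $\sigma$ for the winner of the unpruned game. A \emph{gap} of $\mu$ is a move of this player that occurs in a play according to $\sigma$ and is not admitted, while all the preceding moves of both players are admitted.

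If the verdict is wrong, there is a gap. Indeed, let $\sigma$ play against a strategy that wins the pruned game for the other player. Since $\sigma$ wins every completed play, it must at some point prescribe a move that is not admitted. The first such move is a gap.

\begin{thr}\label{stakes}
Let $\mu_1\le\dots\le\mu_T$ be tables of stakes, let $v_t$ be a gap of $\mu_t$, and let $\mu_{t+1}(v_t)>\mu_t(v_t)$ for $t<T$. Then
\[
T\le(n+1)^{q^2}+\frac2q\,\|\mu_T\| .
\]
\end{thr}

\begin{proof}
Put $A=\{v_1,\dots,v_T\}$ and $M=\|\mu_T\|$. If $v$ occurs $j$ times in the sequence, last as $v_t$, then $j-1\le\mu_t(v)\le\mu_T^+(v')/q$. For $v\in A$, the position $v'$ departs from $\sigma$ at its last move and nowhere earlier. So none of these positions is a prefix of another, and summation gives
\begin{equation}\label{first}
T\le|A|+M/q .
\end{equation}

Consider the tree of all prefixes of elements of $A$. For $u$ in this tree, let $t(u)$ be the last $t$ with $u\sqsubseteq v_t$. Call $u$ \emph{abandoned} if $u'$ is also in the tree and $t(u)<t(u')$. The tree follows $\sigma$, so in this case $u$ and $u'$ are moves of the losing player. Hence, for $t=t(u')$, the move $u'$ is a proper prefix of $v_t$ and is admitted by $\mu_t$. Every element of $A$ extending $u$ has occurred before $t$, and so has a positive stake in $\mu_t$. Therefore
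\[
q\,\mu_T(u')\ge q\,\mu_t(u')>\mu_t^+(u)\ge|\{v\in A:u\sqsubseteq v\}| .
\]
Let $a(v)$ be the number of abandoned prefixes of $v$. Summing over all abandoned $u$, we get $\sum_{v\in A}a(v)\le qM$. Thus at most $M/q$ elements of $A$ have $a(v)\ge q^2$.

At every fork of the tree exactly one of the two moves is abandoned. So a position in the tree is determined by its length and the lengths of its abandoned prefixes. Hence at most $n(n+1)^{q^2-1}$ elements of $A$ have $a(v)<q^2$. Together with \eqref{first}, this proves the theorem.
\end{proof}

\subsection{The oracle prunes every computable game}

Call $n\ge4$ \emph{special} if $\log n$ is a power of two. Each special number is the square of the previous one. Below, $m$ stands either for $n$ throughout or for $\log n$ throughout.

\begin{thr}\label{prune}
Let a game $w_{n,x}$ of depth $n$ be computable, with no time bound, from a special $n$ and $x\in\{0,1\}^m$. For every optimal algorithm of either kind there are $q$ and an oracle machine with the following property. For all large special $n$ and all $x$, it runs in time $n^{O(1)}$, makes nonadaptive queries of length $O(m)$ to $R$, and outputs a table of stakes whose verdict is the winner of $w_{n,x}$.
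\end{thr}

\begin{proof}
We define a machine and a helper for every $q=2^r$, and choose $r$ at the end.

I. \emph{The machine.} With $c$ from Proposition~\ref{disp}, put
\[
\lambda=\log n,\qquad e=2q^2+2c+4,\qquad Q=n^e,\qquad b=(3e+3)\lambda .
\]
A message is a triple $(x,v,i)$, where $v$ is a move padded to $n+1$ bits and $i\in\{0,1\}^n$ is a serial number. Thus $s=m+2n+1\le4n$. We consider only the special $n$ with $n\ge q$, $n\ge2^{12}/\gamma^6$ and $2Q/\gamma<2^n$. For these, Theorem~\ref{code} applies, and a board that is not full carries fewer than $2^n$ messages.

The \emph{levels} are the numbers $k=0,2\lambda,4\lambda,\dots$, up to the first one that is at least $m$. There are at most $n$ of them. The boards $z\in\{0,1\}^k$ of level $k$ consist of strings of length $k+b$. This length is an odd multiple of $\lambda$, so for fixed $r$ it determines both $n$ and $k$.

List the boards in $\Gamma_k(x)$ for all levels $k$, from the highest level to the lowest.\footnote{A similar descent through a series of dispersers is used for on-line matching in \cite{BMVZ}.} The \emph{board of} $x$ is the first board in this list that is not full. It exists because the list ends with $\Lambda$. Let $\mu(v)$ be the number of $i$ for which this board carries $(x,v,i)$. The machine queries all strings of all listed boards and outputs $\mu$. This takes polynomial time, and the queries have length at most $m+2\lambda+b=O(m)$.

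II. \emph{The helper.} For each pair $n,x$, in parallel, it finds a winning strategy by exhaustive search and then repeats the following \emph{step}. It waits for a time $t$, later than that of the previous step, such that all its earlier requests for this pair lie in $N_t$ and the table computed from $N_t$ has the wrong verdict. Let $z$ be the board of $x$ at time $t$. The helper chooses a gap $v$ and a number $i$ such that $z$ does not yet carry $(x,v,i)$, and requests the set $zG_{(x,v,i)}$. Let $Z_r$ be the set of all requested strings.

III. \emph{The number of requests.} Fix $n$ and a level $k$. At most $n^{c+2}2^k$ strings $x$ ever have their board at this level. For the highest level this holds because $2^m\le2^k$. For any other level, all boards in $\Gamma_{k+2\lambda}(x)$ must be full. By Remark~\ref{free} and Proposition~\ref{disp}, this happens for at most $m^c2^{k+2\lambda}$ strings $x$. So at this level the helper works on at most $n^{2c+2}2^k$ pairs $(x,z)$.

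The steps made for one pair $(x,z)$ satisfy the assumptions of Theorem~\ref{stakes}, and all their tables have total at most $2Q/\gamma$. Their number is thus finite and at most $n^{2q^2}+2\|\mu_{x,z}\|/q$, where $\mu_{x,z}$ is the table at the last of them.

Now fix $z$ and consider the latest time at which a step is made on this board, for any $x$. At that time the board is not full and carries all the messages counted in the tables $\mu_{x,z}$. Hence $\sum_x\|\mu_{x,z}\|\le2\alpha_zQ/\gamma$, where $\alpha_z$ is the density of $N$ in the board. The average of $\alpha_z$ over $z\in\{0,1\}^k$ is $\delta_{k+b}$.

One step requests a set of density $2^{-k}/Q$ at length $k+b$. The density of $Z_r$ at this length is therefore at most
\[
\frac{2^{-k}}{Q}\Bigl(n^{2c+2+2q^2}\,2^k+\frac{4Q}{\gamma q}\sum_z\alpha_z\Bigr)=\frac1{n^2}+\frac{4\,\delta_{k+b}}{\gamma q}.
\]
This is $O(2^{-r})$. The sum of the terms $n^{-2}$ over all levels and all special $n\ge q$ is at most $2/q$. So in the prefix case the sum of the densities is also $O(2^{-r})$, by Theorem~\ref{req}(a). These estimates hold whether or not the requests turn out to lie in $N$.

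IV. \emph{Conclusion.} By Theorem~\ref{req}(b) we can fix $r$ with $Z_r\subseteq N$. For each pair $n,x$ the helper makes finitely many steps, and its requests eventually appear in $N_t$. If the table computed from $N$ had the wrong verdict, the helper would make one more step. Hence the verdict is correct.
\end{proof}

\begin{cor}\label{space}
For every optimal algorithm of either kind, every set in $\PS$ is nonadaptively reducible to $R$ in polynomial time. Every set in $\ES$ is recognized in exponential time with queries to $R$ of polynomial length.
\end{cor}

\begin{proof}
By \cite{CKS}, acceptance of an input $y$ in polynomial or exponential space $S\ge l(y)$ is equivalent to a win for player $1$ in a game of depth $S^{O(1)}$, with $w$ computable from $y$ in time $S^{O(1)}$. Take $m=n$ for $\PS$ and $m=\log n$ for $\ES$. Take the least special $n$ that is at least this depth and has $m>l(y)$. Pad $y$ to a string $x$ of length $m$, and add idle moves to the game. For pairs $n,x$ not obtained in this way, take a constant game. Now apply Theorem~\ref{prune} and compute the verdict. The finitely many exceptional inputs are handled by a table.
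\end{proof}

Together with Proposition~\ref{afg}, this proves Theorem~\ref{main}(a).

\section{Adaptive Reductions}

Here we show that polynomially many adaptive queries can replace reading an exponentially large part of $R$ and computing with it for exponential time. Both theorems of this section hold for every optimal algorithm of either kind.

\subsection{Short lists}

\begin{thr}\label{list}
Let $p$ be a polynomial. Let a string $f(n)$ of length at most $p(n)$ be computed from $n$ and $R_{\le p(n)}$ by an algorithm that halts on every table. Then some polynomial-time machine with oracle $R$, given $1^n$ with $n$ large, outputs a list containing $f(n)$.
\end{thr}

\begin{proof}
We may assume that $p(n)\ge n$ and that the algorithm always outputs at most $p(n)$ bits. Put $k=p(n)+1$ and pad its outputs to length $s=k$. Let $j=c_1\lceil\log k\rceil$ for a large constant $c_1$, let $Q=2^j$, and let $b=O(\log k)$ be the least value allowed in Theorem~\ref{code}. For large $n$ we have $j,b<k$, so the constants in our uses of Remark~\ref{coarse} do not depend on $c_1$.

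First we find a board $z\in\{0,1\}^k$ that is not full.\footnote{Building a random string in small increments goes back to \cite{ABKMR}, and the use of expanding graphs to raise complexity to \cite{BFNV}.} Let $Y_k$ be the set of such $z$, and let $Y_m=R\cap\{0,1\}^m$ for $m<k$. All these sets have density at least $\gamma$ and enumerable complements. For $x$ of length $m$, where $j\le m<k$, put
\[
\Delta(x)=\{uv:\ u\in\Gamma_{m-j}(x),\ l(v)=j+1\}.
\]
Apply Proposition~\ref{disp} to the set of $(m-j)$-bit prefixes of elements of $Y_{m+1}$. It shows that at most $k^c2^{m-j}$ strings $x$ have $\Delta(x)\cap Y_{m+1}=\emptyset$. These strings can be enumerated from $k,m,j,b$. By Remark~\ref{coarse}, they are compressible if $c_1$ is large.

The machine finds the first random string of length $j$ by exhaustive search. It then repeatedly replaces its current string $x\in Y_m$ by the first element of $\Delta(x)\cap Y_{m+1}$. In polynomial time it reaches some $z\in Y_k$. It outputs all the messages on this board.

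At each time $t$ the helper runs the same search, and the algorithm for $f$, with $N_t$ in place of $N$. If the search succeeds, the helper obtains a pair $(z_t,f_t)$ and requests $z_tG_{f_t}$. The outcome can change only when a string shorter than $k$ enters $N_t$, or when one of the $2^k$ boards becomes full. So at most $2^{k+1}$ pairs occur, and at most $2^{k+1+b-j}$ strings of length $k+b$ are requested. By Remark~\ref{coarse} they are all compressible if $c_1$ is large. In particular, the board $z$ carries $f(n)$.
\end{proof}

\subsection{From exponential to polynomial time}

We need the following fact, whose assumptions $R$ satisfies.

\begin{prp}[Allender, Buhrman, Kouck\'y, van Melkebeek, Ronneburger \cite{ABKMR}]\label{circ}
Let a set $T$ have density bounded away from zero at all lengths, and let every sufficiently long $y\in T$ have plain complexity at least $l(y)/2$. Then the halting problem is decided by circuits of polynomial size with oracle gates for $T$.
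\end{prp}

This gives no way of finding the circuits. Two applications of Theorem~\ref{list} will find the one we need.

\begin{thr}\label{collapse}
If $L$ is recognized in time $2^{n^{O(1)}}$ with queries to $R$ of polynomial length, then $L\in\PP^R$. In particular, $\PP^R=\NP^R=\PS^R$, where the space bound includes the queries.
\end{thr}

\begin{proof}
For some polynomial $p$, a one-tape machine computes the table of $L$ on $\{0,1\}^n$ from $n$ and $R_{\le p(n)}$ in exponential time. Consider the space-time diagram of this computation. Each cell of its first row can be found with at most one query to $R$, and every other cell is determined by the three cells above it.

The table $R_{\le p(n)}$ can be computed from $n$ and the number of compressible strings of length at most $p(n)$. So every bit of the diagram is the answer to an instance of the halting problem of polynomial length, formed from this number and the address of the bit. By Proposition~\ref{circ}, for some polynomial $p_1$ there is a circuit of size at most $p_1(n)$, with gates for $R$, that maps the address of a cell to its contents.

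A \emph{fault} of a circuit of this format is an address at which its outputs disagree with the true first row or violate the local rule. Whether a given address is a fault can be checked in polynomial time with oracle $R$. A circuit without faults describes the true diagram.

Let $f(n)$ be the first circuit of size at most $p_1(n)$ without faults, or $\Lambda$ if there is none. It is found by a finite search that uses only a polynomial initial range of lengths of $R$. Theorem~\ref{list} gives a list of circuits containing $f(n)$.

Let $g(n)$ be the sequence of the first faults of the faulty circuits in this list. It too satisfies the assumptions of Theorem~\ref{list}, with a larger polynomial. So we obtain a second list, containing $g(n)$. Test every circuit of the first list at every address occurring in the second, and discard those found faulty. Exactly the circuits without faults remain, and $f(n)$ is among them. Use any of them to read the required bit of $L$ from the last row.
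\end{proof}

Corollary~\ref{space} now gives $\ES\subseteq\PP^R$. Together with Proposition~\ref{afg}, this proves Theorem~\ref{main}(b).

\section{Plain Complexity}

The prefix volume restriction gives the helper one budget for all lengths. The plain restriction gives it a separate budget at each length. This allows it to transmit statements that the reduction has no means of checking.

\subsection{Reading an enumerable set from the densities}

Kummer \cite{Kum} proved that the plain random strings are truth-table complete. His reduction is disjunctive, and no computable time bound for such reductions works for all $U$ \cite{ABK}. We give a reduction of another kind, with an explicit bound. Like his, it rests on the fact that a density can increase by a fixed amount only a bounded number of times.

\begin{thr}\label{relay}
For every optimal plain algorithm and every enumerable set $A$ of natural numbers, one can decide whether $i\in A$ in time $2^{O(i)}$, given the table $R_{\le O(i)}$.
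\end{thr}

\begin{proof}
Let $B=2^r$, where $r$ will be chosen later. The \emph{height} of a length $\ell$ is $\lfloor B\delta_\ell\rfloor$. Its height at time $t$ is defined in the same way from $N_t$. Heights never decrease and never exceed $B-1$.

Let $h\ge1$ be least such that $V=2^h$ exceeds $2Bh$. Divide the lengths $\ell\ge r$ into consecutive blocks $I_0,I_1,\dots$ of $V^B$ lengths each. Label the lengths in each block by the words of length $B$ in an alphabet of $V$ letters.

For each block $I_i$ the helper keeps a \emph{pointer} $\pi_i$. This is a word in the same alphabet, initially empty, which can only be extended. The block also has one \emph{flag} for each letter. Flags are initially down, and a raised flag stays up. One flag of $I_i$ is raised when $i$ is enumerated into $A$. Another $2Bh$ flags record the pointer of the next block, written with $h$ bits per letter. Namely, the flag assigned to a pair $(d,\beta)$ is raised when the $d$-th bit of $\pi_{i+1}$ becomes defined and equals $\beta$. The remaining flags stay down.

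The \emph{group} of the flag $a$ consists of the lengths in $I_i$ whose labels begin with $\pi_ia$. The group is \emph{lit} if all its lengths have height greater than $l(\pi_i)$. In every block the helper performs the following actions whenever they apply.
\begin{enumerate}
\item If a flag $a$ is down and its group is lit, it replaces $\pi_i$ by $\pi_ia$.
\item If a flag is up and has not been served under the current pointer, it \emph{serves} the flag. That is, at each length $\ell$ in its group it requests $2^\ell/B$ strings outside $N_t$, or all such strings if there are fewer.
\end{enumerate}

Every length whose label begins with $\pi_i$ has height at least $l(\pi_i)$. This holds initially and is preserved by action 1. In particular $l(\pi_i)\le B-1$, so the groups are nonempty and each pointer reaches a final value.

Suppose that a length is served for the flag $a$ under the pointer $\pi$. Since this flag stays up, $\pi$ can be extended only by a letter other than $a$. So the length is never served again. Thus the requests have density at most $2^{-r}$ at every length. By Theorem~\ref{req}(b), we can fix $r$ for which they all lie in $N$. As $\delta_\ell<1$, each service then requests exactly $2^\ell/B$ strings, and the final height exceeds the height at the time of service.

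Consider the final state. A flag that is up has been served under the final pointer, so its group is lit. The group of a flag that is down is not lit, since otherwise action 1 would apply. Therefore $\pi_i$ and the heights in $I_i$ determine all flags of this block. They tell us whether $i\in A$, and they give $\pi_{i+1}$.

The final value of $\pi_0$ is built into the reduction. Starting from it, the reduction decodes the blocks $I_0,\dots,I_i$ in turn. It needs only the heights of lengths less than $r+(i+1)V^B$.
\end{proof}

\begin{rem}
By Theorems~\ref{relay} and~\ref{collapse}, the set $\{1^i:i\in A\}$ is invariantly reducible to the plain random strings. The set $\{1^{2^i}:i\in A\}$ is invariantly nonadaptively reducible. So, in contrast with the prefix case, both classes contain undecidable sets. We do not determine which undecidable sets they contain.
\end{rem}

\subsection{Decidable sets}

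A constant number of reliable bits is enough to single out one long message from a list of constant size.

\begin{thr}\label{long}
Let $F$ be a computable function with $l(F(j))=2^j$. For every optimal plain algorithm, $F(j)$ can be computed in time $2^{O(j)}$ from the table $R_{\le O(j)}$.
\end{thr}

\begin{proof}
Use Theorem~\ref{code} with $s=2^j$, $Q=2^r$ and $b=b_j=2j+3r+8+6\log(1/\gamma)$. For every $j$, the helper requests $G_{F(j)}\subseteq\{0,1\}^{b_j}$. The lengths $b_j$ are distinct, so by Theorem~\ref{req}(b) we can fix $r$ for which all the requests lie in $N$.

The board $\{0,1\}^{b_j}$ is not full. It carries at most $D=2Q/\gamma$ messages, one of which is $F(j)$. Let $A$ consist of the numbers $Dj+u$, $0\le u<D$, such that this board carries more than $u$ messages lexicographically smaller than $F(j)$. The set $A$ is enumerable. Applying Theorem~\ref{relay} to it, we learn the place of $F(j)$ in the list of messages.
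\end{proof}

\begin{cor}\label{plain}
For every optimal plain algorithm, every decidable set belongs to $\PP^R$, and every decidable set in $\PSp$ is nonadaptively reducible to $R$ in polynomial time.
\end{cor}

\begin{proof}
For the first claim, let $F(j)$ be the table of the set on $\{0,1\}^j$, and apply Theorems~\ref{long} and~\ref{collapse}.

For the second, take for each input length the first correct advice string of the prescribed positive length. It can be computed, since the set is decidable. Let $F(j)$ consist of the first $2^j$ bits of the concatenation of these strings. The advice for an input $y$ is contained in some $F(j)$ with $j=O(\log l(y))$. So it is obtained in polynomial time by querying all strings of logarithmic length.

As in Corollary~\ref{space}, membership of $y$ is equivalent to a win in a game whose function $w$ is computable in polynomial time from $y$ and the advice. This family of games is computable, so Theorem~\ref{prune} applies. Its queries do not depend on the advice. We make both sets of queries at once, and then compute the verdict.
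\end{proof}

This proves Theorem~\ref{main}(d) and the ``if'' part of (c).

\subsection{The limit of nonadaptive reductions}

It remains to prove the upper bound in (c). As in \cite{MP,AFG}, we build an optimal algorithm by playing games against the enumeration of compressible strings. Now there is a separate budget to respect at each length. We keep all of them by raising the price of a length as we overspend on it.\footnote{The prices are the gradient of a quadratic potential, as in Blackwell's approachability theorem \cite{Bla}.}

\begin{thr}\label{upper}
If $L$ is decidable and $L\notin\PSp$, then for some optimal plain algorithm there is no nonadaptive polynomial-time reduction of $L$ to $R$.
\end{thr}

\begin{proof}
Take an optimal plain $U_0$ and put $N^0=\{y:C_{U_0}(y)+3<l(y)\}$. This set has density less than $1/8$ at every length. We will enumerate a set $Z$ of density at most $1/4$ at every length. Let $U(000p)=U_0(p)$, and let $U(1p)$ be the string with number $p$ among the strings of length $l(p)+2$ in the enumeration of $Z$. Then $U$ is optimal, and its set of compressible strings is $N=N^0\cup Z$.

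Let $M_1,M_2,\dots$ list all nonadaptive oracle machines, each infinitely often, with $M_e$ stopped after $n^e$ steps on inputs of length $n$. The $e$-th process will make $M_e$ err on some input. It puts into $Z$ only strings with lengths in $(a_e,a_{e+1}]$, for a computable sequence $0=a_1<a_2<\dots$. All processes run in parallel. Fix $e$ and write $a=a_e$.

I. \emph{A contest.} For a given large $n$ put
\[
k=\lceil(e+1)\log n\rceil,\qquad\kappa=128k,\qquad\varepsilon=k^{-4},\qquad
\varphi(d)=d+\tfrac\kappa2\max(d,0)^2 .
\]
Call the lengths in $(a,k]$, and the strings of these lengths, \emph{middle}. A \emph{state} consists of a set $X$ of strings of length at most $k$ and, for each middle $\ell$, a multiple $d_\ell$ of $2^{-k}$ in $[-1,1]$. A middle string of length $\ell$ \emph{costs} $\varphi'(d_\ell)2^{-\ell}$. Note that $1\le\varphi'(d_\ell)\le1+\kappa$.

The \emph{answer} on $x\in\{0,1\}^n$ is the output of $M_e$ when the strings in $X$ and all strings longer than $k$ are declared compressible, and the others random. Players $0$ and $1$ contest this answer. The player whose name differs from the current answer must reverse it by adding middle strings to $X$. Each player may spend at most $\varepsilon$ in total, with the costs held fixed. A player who cannot move loses.

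A state takes $n^{O(1)}$ bits, and a contest has at most $2^{k+1}=n^{O(1)}$ moves. So the winner can be computed from $x$ and the initial state in polynomial space. Since $L\notin\PSp$, there are arbitrarily large $n$ such that, for every state, some $x\in\{0,1\}^n$ has a winner different from $L(x)$. Since $L$ is decidable, we can find such an $n$. Take it so large that $k\ge a+2$ and
\begin{equation}\label{large}
2^{a+1}\varepsilon+J\kappa\varepsilon^2\le1,\qquad J\le n/4,\qquad
\text{where }J=2^{a+1}+k(1+\kappa)/\varepsilon .
\end{equation}
Put $a_{e+1}=\max(k,n^e)$.

II. \emph{The process.} The process records in $X$ the strings of length at most $k$ that it has seen in $N^0\cup Z$, starting from the empty set. Middle strings that it adds itself are \emph{own}, and those first seen in $N^0$ are \emph{foreign}. The process works in rounds. At the start of a round it sets $d_\ell$ equal to the density of own strings minus the density of foreign strings at length $\ell$.

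It then chooses an $x$ whose winner in this state differs from $L(x)$, and puts into $Z$ all queries of $M_e$ on $x$ that are longer than $k$. It follows the winning strategy and puts its moves into $Z$. The foreign strings that have arrived since its last move, or since the start of the round, are treated as a move of the opponent as soon as they reverse the answer. The round ends immediately if
\begin{itemize}
\item[(i)] a new string of length at most $a$ is recorded, or
\item[(ii)] the total cost of the foreign strings of this round exceeds $\varepsilon$.
\end{itemize}

Fewer than $2^{a+1}$ rounds end by (i). All foreign strings together cost at most $k(1+\kappa)$, so at most $k(1+\kappa)/\varepsilon$ rounds end by (ii). Thus there are at most $J$ rounds, and the last one never ends. In that round the opponent's moves are legal, so the process always has a reply. The final answer therefore differs from $L(x)$. The long queries lie in $Z$, and $X$ eventually contains exactly the strings of $N$ of length at most $k$. So this answer is the true output of $M_e$ with oracle $R$.

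III. \emph{The density of $Z$.} At a length above $k$ the process adds at most $Jn^e$ strings. Their density is at most $J/n\le1/4$.

For the middle lengths consider $\Phi=\sum_\ell\varphi(d_\ell)$, which is initially zero. In a given round let $p_\ell=\varphi'(d_\ell)$, and let $u_\ell$ and $f_\ell$ be the densities of the new own and foreign strings. Then $\sum p_\ell u_\ell\le\varepsilon$. If the round ends by (ii), choose $0\le g_\ell\le f_\ell$ with $\sum p_\ell g_\ell=\varepsilon$. Otherwise put $g_\ell=0$. In both cases $\sum u_\ell\le\varepsilon$ and $\sum g_\ell\le\varepsilon$.

The function $\varphi$ is increasing, and its derivative has Lipschitz constant $\kappa$. So the round increases $\Phi$ by at most
\[
\sum_\ell\bigl(\varphi(d_\ell+u_\ell-g_\ell)-\varphi(d_\ell)\bigr)
\le\sum_\ell p_\ell(u_\ell-g_\ell)+\frac\kappa2\sum_\ell(u_\ell-g_\ell)^2 .
\]
This is at most $\kappa\varepsilon^2$ for a round ending by (ii). For each of the at most $2^{a+1}$ other rounds, including the last, it is at most $\varepsilon+\kappa\varepsilon^2$. By \eqref{large}, the final differences $d_\ell$ satisfy $\Phi\le1$. Each of them is at least $-1/8$, so
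\[
64k\max(d_\ell,0)^2\le1+k/8\le k .
\]
Hence $d_\ell\le1/8$, and the own strings have density at most $1/4$ at each middle length. This completes the proof of Theorem~\ref{upper}, and with it that of Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{All} E.~Allender. Curiouser and curiouser: the link between incompressibility and complexity. \emph{Computability in Europe}, 2012.

\bibitem{ABK} E.~Allender, H.~Buhrman, M.~Kouck\'y. What can be efficiently reduced to the Kolmogorov-random strings? \emph{Ann. Pure Appl. Logic} 138 (2006), 2--19.

\bibitem{ABKMR} E.~Allender, H.~Buhrman, M.~Kouck\'y, D.~van Melkebeek, D.~Ronneburger. Power from random strings. \emph{SIAM J. Comput.} 35 (2006), 1467--1493.

\bibitem{ADFHT} E.~Allender, G.~Davie, L.~Friedman, S.~Hopkins, I.~Tzameret. Kolmogorov complexity, circuits, and the strength of formal theories of arithmetic. \emph{Chicago J. Theoret. Comput. Sci.}, 2013.

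\bibitem{AFG} E.~Allender, L.~Friedman, W.~Gasarch. Limits on the computational power of random strings. \emph{Inform. and Comput.} 222 (2013), 80--92.

\bibitem{BMVZ} B.~Bauwens, A.~Makhlin, N.~Vereshchagin, M.~Zimand. Short lists with short programs in short time. \emph{Comput. Complexity} 27 (2018), 31--61.

\bibitem{Bla} D.~Blackwell. An analog of the minimax theorem for vector payoffs. \emph{Pacific J. Math.} 6 (1956), 1--8.

\bibitem{BFKL} H.~Buhrman, L.~Fortnow, M.~Kouck\'y, B.~Loff. Derandomizing from random strings. \emph{IEEE Conference on Computational Complexity}, 2010.

\bibitem{BFNV} H.~Buhrman, L.~Fortnow, I.~Newman, N.~Vereshchagin. Increasing Kolmogorov complexity. \emph{STACS}, 2005.

\bibitem{CDELM} M.~Cai, R.~Downey, R.~Epstein, S.~Lempp, J.~Miller. Random strings and tt-degrees of Turing complete c.e.\ sets. \emph{Log. Methods Comput. Sci.} 10(3), 2014.

\bibitem{CKS} A.~Chandra, D.~Kozen, L.~Stockmeyer. Alternation. \emph{J. ACM} 28 (1981), 114--133.

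\bibitem{GS} V.~Guruswami, M.~Sudan. Improved decoding of Reed--Solomon and algebraic-geometry codes. \emph{IEEE Trans. Inform. Theory} 45 (1999), 1757--1767.

\bibitem{Hir1} S.~Hirahara. Unexpected power of random strings. \emph{ITCS}, 2020.

\bibitem{Hir2} S.~Hirahara. Unexpected hardness results for Kolmogorov complexity under uniform reductions. \emph{STOC}, 2020.

\bibitem{HK} S.~Hirahara, A.~Kawamura. On characterizations of randomized computation using plain Kolmogorov complexity. \emph{Computability} 7 (2018).

\bibitem{Kum} M.~Kummer. On the complexity of random strings. \emph{STACS}, 1996.

\bibitem{Lev} L.~A.~Levin. Some theorems on the algorithmic approach to probability theory and information theory. Dissertation, 1971. English translation: arXiv:1009.5894.

\bibitem{Mil} A.~Milovanov. Limit on the computational power of $\mathrm C$-random strings. arXiv:2605.16261, 2026.

\bibitem{MP} An.~Muchnik, S.~Positselsky. Kolmogorov entropy in the context of computability theory. \emph{Theoret. Comput. Sci.} 271 (2002), 15--35.

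\bibitem{SUV} A.~Shen, V.~Uspensky, N.~Vereshchagin. \emph{Kolmogorov Complexity and Algorithmic Randomness}. AMS, 2017.

\bibitem{TUZ} A.~Ta-Shma, C.~Umans, D.~Zuckerman. Lossless condensers, unbalanced expanders, and extractors. \emph{Combinatorica} 27 (2007), 213--240.

\end{thebibliography}
\end{document}
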